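\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{frem}[lemma]{Final remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\eps}{\varepsilon}
\newcommand{\impl}[2]{\medskip\noindent{\boldmath$#1)\Rightarrow #2)$}\quad}

\title{\bf The Johnson--Lindenstrauss lemma and\\ the distance to Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A Banach space $X$ satisfies the Johnson--Lindenstrauss lemma if any $N$ of its
points can be mapped linearly, with bounded distortion, into a subspace of $X$
of dimension $O(\log N)$. Johnson and Naor showed that the $n$-dimensional
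subspaces of such a space are within distance $2^{2^{O(\log^*n)}}$ of Hilbert
space. They gave an example where the distance is at least $2^{c\alpha(n)}$,
$\alpha$ the inverse Ackermann function, and asked for the true rate. We prove
the matching upper bound
\[ d(E,\ell_2^n)\le C^{1+\alpha(n)}. \]
We also characterize these spaces: $X$ satisfies the Johnson--Lindenstrauss
lemma if and only if every $n$-dimensional subspace contains a uniformly
complemented, uniformly Euclidean subspace of codimension $O(\log n)$. In
particular $X$ is a weak Hilbert space, and the property passes to subspaces,
quotients and duals.
\end{abstract}

\section*{Introduction}

By the lemma of Johnson and Lindenstrauss \cite{JL}, the distances between $N$
points of a Hilbert space are almost preserved by a suitable operator of rank
$O(\log N)$. Following \cite{JN}, we say that a Banach space $X$
\emph{satisfies the J-L lemma} if there are constants $K,D\ge1$ such that for
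all $x_1,\dots,x_N\in X$ some operator $L:X\to X$ of rank at most $K\log N$
satisfies
\[ \|x_i-x_j\|\le\|Lx_i-Lx_j\|\le D\|x_i-x_j\|\qquad(1\le i,j\le N). \]
We will determine these spaces and find out how far they can be from Hilbert
space. The distance is measured by
\[ d_n(X)=\sup\{d(E,\ell_2^{\dim E}) : E\subset X,\ \dim E\le n\}. \]
Write $F^{(k)}$ for the $k$-fold iterate of a function $F$. Put $F_0(n)=n+1$
and $F_{j+1}(n)=F_j^{(n)}(n)$. The inverse Ackermann function is
$\alpha(n)=\min\{j:F_j(2)\ge n\}$.

\begin{thm}\label{main}
Let $X$ be a real Banach space. Each of the following conditions implies the
other three.
\begin{enumerate}
\item[i)] $X$ satisfies the J-L lemma.
\item[ii)] There is a constant $c$ such that, for all $n$, any finite sequences
$(x_i)$, $(y_j)$ in an $n$-dimensional subspace of $X$ with
$\sum_j x^*(y_j)^2\le\sum_i x^*(x_i)^2$ for all $x^*\in X^*$ satisfy
\[ \Big(\sum_j\|y_j\|^2\Big)^{\frac12}\le c\Big(\sum_i\|x_i\|^2\Big)^{\frac12}
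 +c\,(\log n)^{\frac14}\sup_{\|x^*\|\le1}\Big(\sum_i x^*(x_i)^2\Big)^{\frac12}. \]
\item[iii)] $X$ is log-Hilbertian: there is a constant $c$ such that every
$n$-dimensional $E\subset X$ admits a projection of norm at most $c$ onto a
subspace $H\subset E$ with $\dim E/H\le c\log n$ and
$d(H,\ell_2^{\dim H})\le c$.
\item[iv)] There is a constant $c$ such that for every $n$ some operator
$T:X\to X$ of rank at most $c\log n$ satisfies
\[ \|A\otimes(I-T):\ell_2^n(X)\to\ell_2^n(X)\|\le c
 \quad\text{for all contractions $A$ on $\ell_2^n$.} \]
\end{enumerate}
A space with these properties is a weak Hilbert space, and
\[ d_n(X)\le C^{1+\alpha(n)}\qquad(n\in\mathbb N), \]
where $C$ depends only on the constants $K$ and $D$ in i).
\end{thm}

The first obstructions to linear dimension reduction were found by Charikar and
Sahai \cite{CS} for $L_1$, and by Lee, Mendel and Naor \cite{LMN} for $L_p$,
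$p\ne2$. For general spaces the best previous estimate we know of is the
following one from \cite{JN}. Here $\log^*$ is the inverse of the tower
function.

\begin{thm}[Johnson, Naor]\label{jnup}
If $X$ satisfies the J-L lemma, then $d_n(X)\le2^{2^{O(\log^*n)}}$.
\end{thm}

Johnson and Naor also observed that iii) implies i). Together with work on
Tsirelson's space, notably \cite{JO,CJT,BE}, this gave them a non-Hilbertian
example.

\begin{thm}[Johnson, Naor]\label{jnlow}
The $2$-convexified Tsirelson space $T^{(2)}$ satisfies the J-L lemma, and
$d_n(T^{(2)})\ge2^{c\alpha(n)}$ for an absolute constant $c>0$.
\end{thm}

In \cite[Section 4, item 4]{JN} they ask for the true rate, and which of the two
bounds is closer to it. By Theorem \ref{main} the rate in Theorem \ref{jnlow}
is optimal up to the value of $c$. Moreover, their sufficient condition iii) is
necessary.

The idea behind the estimate for $d_n(X)$ is taken from Junge
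\cite[Section 2]{JU}. He shows that the optimal cotype space of a Banach space
is concave with respect to itself. A sequence of length $n$ can then be cut
into $\log n$ blocks, and each block can be treated as a single coordinate. This
costs a constant factor and can be repeated, which leads to his bounds by
iterated logarithms. For Tsirelson's space and for weak Hilbert lattices,
similar iterations over disjointly supported blocks are known to run through
the whole Ackermann hierarchy \cite{CJT,BE,NT}.

A space which satisfies the J-L lemma need not have an unconditional basis
\cite{SU}, so we have no coordinates to group. Our blocks will be martingale
differences, taken at very distant scales. The role of self-concavity is played
by a two-sided martingale inequality, and each application raises the level in
the Ackermann hierarchy by one. This is done in Section 2.

The iteration starts from ii), and the main work in Section 1 is to derive ii)
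from i). As in \cite[Section 1]{JU}, we keep track of the weak $\ell_2$ norm of
the vectors and estimate a best constant in terms of itself. The new point is
to apply the J-L lemma also to averages of a bounded number of the given
vectors. This prevents $L$ from gathering the vectors into a few clusters,
whereas Sudakov's inequality would produce such clusters if type $2$ failed
badly.

\section*{Preliminaries}

All spaces are real, $\log x$ stands for $\max\{1,\ln x\}$, and $d_n=d_n(X)$.
By $(g_j)$ and $(\eps_j)$ we denote independent standard gaussian variables and
independent signs. We refer to \cite{TJ} for the $2$-summing norm $\pi_2$, the
gaussian norm $\ell$, the norm $\gamma_2$ of factorization through Hilbert
space, and the approximation numbers $a_k$. Recall that
$\ell(u)\le\pi_2(u)\le(\operatorname{rank}u)^{1/2}\|u\|$, and that the nuclear
norm of $vu$ is at most $\pi_2(v)\pi_2(u)$.

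A \emph{random vector} is a function $\eta$ from a finite probability space
$\Omega$ to $X$. Its rank $\rk\eta$ is the dimension of the span of its values,
its covariance is $q_\eta(x^*)=\E\,x^*(\eta)^2$, and
$\|\eta\|_2=(\E\|\eta\|^2)^{1/2}$. With $u_\eta:L_2(\Omega)\to X$,
$u_\eta h=\E\,h\eta$, we put
\[ w(\eta)=\|u_\eta\|=\sup_{\|x^*\|\le1}q_\eta(x^*)^{1/2},\qquad
 \ell(\eta)=\ell(u_\eta),\qquad \pi(\eta)=\pi_2(u_\eta). \]
We write $\xi\prec\eta$ if $q_\xi\le q_\eta$. Equivalently,
$\xi=(A\otimes I)\eta$ for a contraction $A$ between the two $L_2$ spaces; we
then simply write $\xi=A\eta$. Conditional expectations are examples of such
contractions. The quantities $\rk,w,\ell,\pi$ are monotone for $\prec$. We have
$\pi(\eta)=\sup\{\|\xi\|_2:\xi\prec\eta\}$ and
\begin{equation}\label{basic}
 w(\eta)\le\|\eta\|_2\le\pi(\eta)\le\sqrt{\rk\eta}\;w(\eta),\qquad
 \ell(\eta)\le\pi(\eta).
\end{equation}
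Let $\Delta(a,n)$ be the least constant such that
\[ \pi(\eta)\le\Delta(a,n)\big(\|\eta\|_2+a\,w(\eta)\big)
 \qquad\text{whenever }\rk\eta\le n. \]
It is non-increasing in $a$ and non-decreasing in $n$. Condition ii) says that
$\Delta((\log n)^{1/4},n)$ is bounded.

The following facts are standard.

\begin{enumerate}
\item[(P1)] Let $\rk\eta\le n$, $n\ge2$. Without changing $q_\eta$ and
$\|\eta\|_2$ we can arrange that $\|\eta(\cdot)\|$ is constant and that $\eta$
has at most $n^2$ values. This follows from a change of density and
Carath\'eodory's theorem, since $n(n+1)/2+1\le n^2$. In particular the supremum
giving $\pi(\eta)$ is attained. If the number of values does not matter, we can
also get $\E\eta=0$ by multiplying with an independent sign.

\item[(P2)] If $\dim E\le n$ and $R:E\to X$, then
\[ \gamma_2(R)=\sup\{\|R\xi\|_2:\xi\prec\eta,\ \|\eta\|_2\le1\}
 =\sup_A\|A\otimes R:\ell_2^{n^2}(E)\to\ell_2^{n^2}(X)\|, \]
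where $\xi,\eta$ are $E$-valued and $A$ runs over the contractions. The first
equality is the Lindenstrauss--Pe{\l}czy\'nski criterion
\cite[Chapter 2]{P2}, and the second follows from Carath\'eodory's theorem.
Hence $d_n$ is the least constant with $\pi(\eta)\le d_n\|\eta\|_2$ for
$\rk\eta\le n$. Taking adjoints gives $d_n(X^*)\le d_{n^2}(X)$.

\item[(P3)] For independent copies $\eta_1,\dots,\eta_s$ of $\eta$,
symmetrization gives
\[ \Big\|\frac1s\sum_{i=1}^s\eta_i-\E\eta\Big\|_2\le\frac{2d_s}{\sqrt s}\|\eta\|_2. \]

\item[(P4)] Let $u:\ell_2^n\to X$ and let $G$ be an $n\times m$ standard
gaussian matrix. Chevet's inequality states
$\E\|uG\|\le\ell(u)+\sqrt m\|u\|$. The variance of $\|uG\|$ is at most
$\|u\|^2$, so $(\E\|uG\|^2)^{1/2}\le\ell(u)+2\sqrt m\|u\|$. By Sudakov's
inequality, a bounded set $V\subset\ell_2^k$ can be covered by $R\ge2$ balls of
radius $C_0(\log R)^{-1/2}\,\E\sup_{z\in V}\sum_jg_jz_j$, with $C_0$ absolute.
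See \cite[Chapter 3]{LT}.

\item[(P5)] Suppose $d_n\le\varphi(n)=o(\sqrt n)$. Then $X$ does not contain
$\ell_1^n$'s uniformly and is $K$-convex by Pisier's theorem \cite{P1}. So there
is a $\kappa$ such that for all $y_1,\dots,y_k\in X$ there are $y_j^*\in X^*$
with
\[ \sum_jy_j^*(y_j)=\Big\|\sum_jg_jy_j\Big\|_2,\qquad
 \Big\|\sum_jg_jy_j^*\Big\|_2\le\kappa. \]
The constant $\kappa$ depends only on $\varphi$. Indeed, an $\ell_2$-sum of such
spaces has type $2$ constant at most $\varphi(n)$ on $n$ vectors, and is
therefore again $K$-convex.
\end{enumerate}

Finally, $X$ is a \emph{weak Hilbert space} \cite{P3} if there is a constant $W$
such that $|\det(x_i^*(x_j))_{i,j\le n}|\le W^n$ for all $n$ and all $x_j$,
$x_i^*$ of norm at most one. Such spaces are reflexive, and their duals are weak
Hilbert spaces \cite[Chapters 12--15]{P4}. We will use the following theorem of
Johnson and Pisier \cite{JP}.

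\begin{enumerate}
\item[(P6)] For a weak Hilbert space $Z$ there is a constant $C$ such that for
every finite dimensional $F\subset Z$ some $S:Z\to Z$ satisfies $S|_F=I_F$,
$\|S\|\le C$ and $\operatorname{rank}S\le C\dim F$.
\end{enumerate}

\section{Proof of the equivalences}

We begin with the two easy implications.

\impl{iv}{iii}
Let $\dim E=n$ and let $T$ be the operator which iv) provides for $n^2$. By (P2)
we have $(I-T)|_E=VU$ with $U:E\to\ell_2$, $\|U\|\le c$ and $\|V\|\le1$. The
space $H=E\cap\ker T$ has codimension at most $2c\log n$ in $E$, and
$\|x\|\le\|Ux\|\le c\|x\|$ on $H$. If $Q$ is the orthogonal projection onto
$U(H)$, then $VQU$ projects $E$ onto $H$ with norm at most $c$.\qed

\impl{iii}{i}
This is the argument of \cite[Section 3]{JN}. Let $E$ be the span of
$x_1,\dots,x_N$ and let $P:E\to H$ be as in iii). The Euclidean J-L lemma gives
$L_0:H\to H$ of rank $O(\log N)$ which preserves the distances of the points
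$Px_i$ up to constant factors. On $\ker P\oplus H$ the norm is uniformly
equivalent to the sum of the norms of the two components. So a multiple of
$I-P+L_0P$, composed with any projection of $X$ onto $E$, has the required
properties.\qed

\impl{i}{ii}
Until the end of the proof of Proposition \ref{logs} we assume that $X$
satisfies the J-L lemma. Constants, and the meaning of ``$n$ large'', depend
only on $K$ and $D$. The operator $L$ is controlled only on finitely many
points. The first lemma shows that a good choice of these points also controls
$w(L\eta)$.

\begin{lemma}\label{reduce}
There is a constant $C_1\ge1$ with the following property. Let $n\ge2$,
$s\ge1$, $\rk\eta\le n$, and let $S\subset X$ have at most $n^{2s}$ elements.
Then there is an operator $L$ of rank at most $C_1s\log n$ such that
$\|Lx\|\le D\|x\|$ for $x\in S$, and
\[ \pi(\eta)\le\pi(L\eta),\qquad
 w(L\eta)\le4D\Big(w(\eta)+\frac{\ell(\eta)}{\sqrt{\log n}}\Big). \]
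\end{lemma}

\begin{proof}
Choose $u:\ell_2^n\to X$ with $\|u^*x^*\|^2=q_\eta(x^*)$ for all $x^*$. Let
$m=\lceil\log n\rceil$ and let $G$ be an $n\times m$ gaussian matrix. The mean
of $(GG^*,\|uG\|^2)$ lies in the convex hull of its range. By Carath\'eodory's
theorem and (P4), there are at most $n^2+1$ matrices $G_j$ and convex weights
$\lambda_j$ such that
\[ \sum_j\lambda_jG_jG_j^*=mI,\qquad
 \sum_j\lambda_j\|uG_j\|^2\le\big(\ell(\eta)+2\sqrt m\,w(\eta)\big)^2. \]
Let $\mathcal N$ be a $\frac12$-net of the sphere of $\ell_2^m$ with at most
$5^m$ points. By (P1) there is a $\xi\prec\eta$ with at most $n^2$ values and
$\|\xi\|_2=\pi(\eta)$.

Apply the J-L lemma to the set consisting of $0$, $S$, the values of $\xi$ and
all the sets $uG_j(\mathcal N)$. It has $n^{O(s)}$ elements, and each of them
satisfies $\|x\|\le\|Lx\|\le D\|x\|$. Since $L\xi\prec L\eta$, we get
$\pi(\eta)\le\|L\xi\|_2\le\pi(L\eta)$. Moreover $\|LuG_j\|\le2D\|uG_j\|$. Hence,
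for $\|x^*\|\le1$,
\[ m\,q_{L\eta}(x^*)=\sum_j\lambda_j\|(LuG_j)^*x^*\|^2
 \le4D^2\big(\ell(\eta)+2\sqrt m\,w(\eta)\big)^2.\qedhere \]
\end{proof}

Normalize $\eta$ as in (P1), let $s=1$, and let $S$ be the set of values of
$\eta$. By \eqref{basic} we have $\pi(\eta)\le\sqrt{C_1\log n}\,w(L\eta)$. We
can estimate $w(L\eta)$ either by $D\|\eta\|_2$ or as in the lemma. With
$C_2=4D\sqrt{C_1}$ this gives
\begin{gather}
 d_n\le C_2\sqrt{\log n},\label{crude}\\
 \pi(\eta)\le C_2\big(\ell(\eta)+\sqrt{\log n}\;w(\eta)\big)
 \qquad(\rk\eta\le n).\label{cotype}
\end{gather}
Inequality \eqref{cotype} is a cotype $2$ estimate with an error term. It
remains to bound $\ell(\eta)$. By \eqref{crude} we may use (P5).

\begin{lemma}\label{cluster}
There is a constant $C_3$ with the following property. Let $y$ be a random
vector on $\Omega$ with $\rk y\le k$ and $\|y\|\le D$ pointwise, and let $R\ge2$
be an integer. Then $\Omega$ has a partition into at most $R$ sets such that the
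corresponding conditional expectation $\bar y$ satisfies
\[ \ell(y)\le C_3\Big(\ell(\bar y)+\sqrt{k/\log R}\,\Big). \]
\end{lemma}

\begin{proof}
We may assume $\rk y=k$. Write $y=\sum_{j\le k}h_jy_j$ with $(h_j)$ orthonormal
in $L_2(\Omega)$ and $y_j=\E\,h_jy$. Then $\ell(y)=\|\sum g_jy_j\|_2$. Take
$y_j^*$ from (P5) and define $v:X\to\ell_2^k$ by $vx=(y_j^*(x))_j$. By Sudakov's
inequality, $v(B_X)$ is covered by $R$ balls of radius
$C_0\kappa/\sqrt{\log R}$. Partition $\Omega$ according to the first ball which
contains $vy/D$. Then $\|v(y-\bar y)\|\le2DC_0\kappa/\sqrt{\log R}$ pointwise.
Since $\E\sum h_j^2=k$, we obtain
\[ \ell(y)=\sum_jy_j^*(\E\,h_j\bar y)+\E\sum_jh_j\,y_j^*(y-\bar y)
 \le\kappa\,\ell(\bar y)+2DC_0\kappa\sqrt{k/\log R}.\qedhere \]
\end{proof}

\begin{prop}\label{start}
The sequence $\tau_n=\Delta(n^{1/4},n)$ is bounded.
\end{prop}

\begin{proof}
Note that $\tau_n\le d_n$. By \eqref{crude} we can fix an integer $s$ with
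$2C_2C_3Dd_s/\sqrt s\le\frac18$. Let $n$ be large and put
\[ k=\lceil C_1s\log n\rceil<n,\qquad R=\lfloor n^{1/4}\rfloor. \]
Consider $\eta$ with $\rk\eta\le n$ and $\|\eta\|_2+n^{1/4}w(\eta)\le1$, and put
$M=\pi(\eta)$. By (P1) we may assume that $\eta$ has at most $n^2$ values, all
in $B_X$. Let $S$ be the set of all averages of $s$ values of $\eta$, with
repetitions allowed. Take $L$ from Lemma \ref{reduce} and put $y=L\eta$. Then
\[ \rk y\le k,\qquad\|y\|\le D,\qquad M\le\pi(y),\qquad
 w(y)\le\frac{4D(1+M)}{\sqrt{\log n}}. \]

Let $\bar\eta$ and $\bar y=L\bar\eta$ be the conditional expectations for the
partition given by Lemma \ref{cluster}. We claim that $\bar y$ is small. Since
$\rk\bar\eta\le R$, we have $\|\bar\eta\|_2\le\sqrt R\,w(\eta)\le n^{-1/8}$. Fix
a set of the partition and let $z$ be the value of $\bar\eta$ on it. Let
$\eta_1,\dots,\eta_s$ be independent, each distributed as $\eta$ conditioned on
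this set. Their average belongs to $S$, so Jensen's inequality and (P3) give
\[ \|Lz\|\le\E\Big\|L\Big(\frac1s\sum_i\eta_i\Big)\Big\|
 \le D\,\E\Big\|\frac1s\sum_i\eta_i\Big\|
 \le D\Big(\|z\|+\frac{2d_s}{\sqrt s}\Big). \]
Thus $\|\bar y\|_2\le D(n^{-1/8}+2d_s/\sqrt s)$, and for large $n$ we have
$C_2C_3\|\bar y\|_2\le\frac14$.

By the definition of $\tau_k$,
\[ \ell(\bar y)\le\pi(\bar y)\le\tau_k\|\bar y\|_2+d_kk^{1/4}w(y). \]
Combining this with \eqref{cotype} and Lemma \ref{cluster}, we find
\[ M\le\pi(y)\le\frac{\tau_k}4+C_2C_3\sqrt{\frac k{\log R}}
 +C_2\big(C_3d_kk^{1/4}+\sqrt{\log k}\big)\,w(y). \]
The middle term is at most a constant $C_4$. By \eqref{crude} the last term is
at most a constant times $(\log\log n)^{1/2}(\log n)^{-1/4}(1+M)$, hence at most
$(1+M)/2$ for large $n$. So
\[ \tau_n\le\tfrac12\tau_k+2C_4+1 \]
for all large $n$. Since $k<n$, the assertion follows by induction.
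\end{proof}

Each further use of the J-L lemma gains a logarithm in the error term. The case
$j=1$ of the next proposition is ii).

\begin{prop}\label{logs}
For every $j\ge0$ there is a constant $c_j=c_j(K,D)$ such that
$\Delta((\log^{(j)}n)^{1/4},n)\le c_j$ for all $n$.
\end{prop}

\begin{proof}
The case $j=0$ is Proposition \ref{start}. Assume the assertion for $j$. Let
$\rk\eta\le n$, normalize $\eta$ as in (P1), and apply Lemma \ref{reduce} with
$s=1$ to the set of its values. Then $L\eta$ has rank at most
$k=\lceil C_1\log n\rceil$, and $\log^{(j)}k\le2C_1\log^{(j+1)}n$. Therefore
\[ \pi(\eta)\le\pi(L\eta)\le c_jD\|\eta\|_2
 +4c_jD\big(2C_1\log^{(j+1)}n\big)^{1/4}
 \Big(w(\eta)+\frac{\pi(\eta)}{\sqrt{\log n}}\Big). \]
If $n$ exceeds a bound depending on $j,K,D$, the coefficient of $\pi(\eta)$ on
the right is at most $\frac12$, and this term can be absorbed. For smaller $n$
we use $\pi(\eta)\le\sqrt n\|\eta\|_2$.
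\end{proof}

\impl{ii}{iv}
For the rest of this section we assume ii) with a constant $c\ge1$, and all
constants depend only on $c$. In particular
\begin{equation}\label{crude2}
 d_n\le2c(\log n)^{1/4}.
\end{equation}
We first show that a conditional expectation with few atoms approximates a
bounded random vector in the norm $w$, whatever its rank. The greedy
construction is modelled on the weak regularity lemma of Frieze and Kannan
\cite{FK}. From now on
\[ \Psi(t)=3^{t^4}. \]

\begin{lemma}\label{filtration}
There is an integer $N_0$ with the following property. For every random vector
$\xi$ with $\|\xi\|\le M$ pointwise there are increasing $\sigma$-algebras
$\mathcal F_t$, $t=N_0,N_0+1,\dots$, such that $\mathcal F_t$ has at most
$\Psi(t)$ atoms and $\xi[t]:=\E(\xi\mid\mathcal F_t)$ satisfies
\[ w(\xi-\xi[t])\le M/t. \]
\end{lemma}

\begin{proof}
Let $M=1$ and fix $t$. Starting from the trivial partition, we construct finer
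and finer partitions with conditional expectations $\E_0,\E_1,\dots$. We stop as
soon as $w(\xi-\E_{j-1}\xi)\le1/t$. Otherwise there is an $x_j^*\in B_{X^*}$
such that $\phi_j=x_j^*(\xi)$ satisfies $\|\phi_j-\E_{j-1}\phi_j\|_2>1/t$. We
then split every atom into at most $4t$ parts on which $\phi_j$ varies by at
most $1/(2t)$. It follows that $\|\E_j\phi_j-\E_{j-1}\phi_j\|_2\ge1/(2t)$.

Let $h_j$ be the normalization of $\E_j\phi_j-\E_{j-1}\phi_j$ in $L_2$. The
$h_j$ are orthonormal and $\E\,h_j\phi_j\ge1/(2t)$. If $k$ steps are performed,
then
\[ \frac k{2t}\le\E\Big\langle\sum_{j\le k}h_jx_j^*,\xi\Big\rangle
 \le\Big\|\sum_{j\le k}h_jx_j^*\Big\|_2\le d_k(X^*)\sqrt k\le Ck^{3/5} \]
by (P2) and \eqref{crude2}. So the construction stops after at most
$(2Ct)^{5/2}$ steps. For $t\ge N_0$ the final partition $\mathcal P_t$ has at
most $3^{t^3}$ atoms. Let $\mathcal F_t$ be generated by
$\mathcal P_{N_0},\dots,\mathcal P_t$. It has at most $\Psi(t)$ atoms, and
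$\xi-\xi[t]\prec\xi-\E(\xi\mid\mathcal P_t)$.
\end{proof}

\begin{prop}\label{weak}
$X$ is a weak Hilbert space. Moreover, there is a constant $W$ such that every
$2$-summing operator $v$ from $X$ to a Hilbert space satisfies
$a_n(v)\le W\pi_2(v)/\sqrt n$ for all $n$.
\end{prop}

\begin{proof}
Let $\pi_2(v)\le\sqrt n$ and $x_1,\dots,x_n\in B_X$, and define
$u:\ell_2^n\to X$ by $ue_i=x_i$. We claim that
\begin{equation}\label{det}
 \prod_{j\le n}a_j(vu)\le W^n.
\end{equation}
Since $\|vu\|\le n$, we may assume that $n$ is large. Let $\eta(i)=x_i$ on
$\{1,\dots,n\}$ with the uniform measure, so that $u$ is identified with
$\sqrt n\,u_\eta$. Take $t=\lfloor\frac12(\log n)^{1/4}\rfloor$ in Lemma
\ref{filtration}. The conditional expectation $P$ with respect to $\mathcal F_t$
has rank $r\le\Psi(t)\le\sqrt n$. By ii),
\[ \pi(\eta-\eta[t])\le c\big(2+(\log n)^{1/4}/t\big)\le6c. \]
This means $\pi_2(u(I-P))\le6c\sqrt n$. Hence $vu(I-P)$ has nuclear norm at most
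$6cn$, and so $\sum_{j>r}a_j(vu)\le6cn$. The product in \eqref{det} is therefore
at most $n^{\sqrt n}e^{6cn}\le e^{(6c+1)n}$, as claimed.

For $x_i^*\in B_{X^*}$ the operator $vx=(x_i^*(x))_{i\le n}$ has
$\pi_2(v)\le\sqrt n$. So \eqref{det} gives $|\det(x_i^*(x_j))|\le W^n$.

Now let $v$ be arbitrary with $\pi_2(v)=\sqrt n$, and let $0<\beta<a_n(v)$. Then
$\|(I-Q)v\|>\beta$ for every orthogonal projection $Q$ of rank less than $n$. We
can thus choose $x_1,\dots,x_n\in B_X$ successively such that $vx_j$ has
distance more than $\beta$ from the span of $vx_1,\dots,vx_{j-1}$. The product
of these distances is the left side of \eqref{det}. Hence $\beta\le W$.
\end{proof}

Johnson proved that weak Hilbert spaces are asymptotically Hilbertian, see
\cite[Chapter 14]{P4}. We need a bound for the codimension, and ii) provides
one.

\begin{prop}\label{asymp}
Let $a,\Lambda\ge1$ and $n$ satisfy $\Delta(a,n^2)\le\Lambda$ and
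$a\,d_{n^2}\le n^{1/4}$. Then there is a closed subspace $Y\subset X$ with
$\codim Y\le W^2a^2$ and $d_n(Y)\le3\Lambda$.
\end{prop}

\begin{proof}
Call $\eta$ \emph{bad} if $\rk\eta\le n$, $\|\eta\|_2=1$ and
$\pi(\eta)>3\Lambda$. By (P2) we have to find $Y$ such that no $Y$-valued random
vector is bad. We may assume that bad vectors exist. We regard covariances as
continuous functions on the weak$^*$ compact ball $B_{X^*}$.

If $\eta_1,\dots,\eta_n$ are bad, their mixture $\eta$ with equal weights has
$\rk\eta\le n^2$, $\|\eta\|_2=1$ and $\pi(\eta)>3\Lambda$. Hence $w(\eta)>2/a$,
that is,
\begin{equation}\label{mix}
 \Big\|\frac1n\sum_{i\le n}q_{\eta_i}\Big\|_\infty>\frac4{a^2}.
\end{equation}
On the span of the values of $\eta$ choose a Euclidean norm with
$\|x\|\le|x|\le d_{n^2}\|x\|$. The elements of $B_{X^*}$ restrict to functionals
of Euclidean norm at most one. Each $q_{\eta_i}$ is given by a positive matrix
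whose trace, and hence Hilbert--Schmidt norm, is at most $d_{n^2}^2$. Therefore
\begin{equation}\label{signs}
 \E_\eps\Big\|\frac1n\sum_{i\le n}\eps_iq_{\eta_i}\Big\|_\infty
 \le\frac{d_{n^2}^2}{\sqrt n}\le\frac1{a^2}.
\end{equation}

Let $q$ be any convex combination of covariances of bad vectors. Draw
$\eta_1,\dots,\eta_n$ independently according to its weights. By symmetrization
and \eqref{signs}, $\E\|q-\frac1n\sum q_{\eta_i}\|_\infty\le2/a^2$. So
\eqref{mix} gives $\max q\ge2/a^2$. We can therefore separate the set of all
such $q$ from the open convex set $\{f:\max f<2/a^2\}$. This yields a
probability measure $\mu$ on $B_{X^*}$ with $\int q_\eta\,d\mu\ge2/a^2$ for
every bad $\eta$.

The canonical operator $v:X\to L_2(\mu)$ has $\pi_2(v)\le1$, and
$\|v\eta\|_2\ge\sqrt2/a$ for every bad $\eta$. For $k=\lceil W^2a^2\rceil$,
Proposition \ref{weak} gives $a_k(v)\le1/a$. So there is a closed subspace $Y$
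with $\codim Y<k$ and $\|v|_Y\|<\sqrt2/a$. No $Y$-valued random vector is bad.
\end{proof}

By \eqref{crude2} the proposition applies for large $n$ with
$a=(\log n^2)^{1/4}$ and $\Lambda=c$. For small $n$ we take $Y=X$. Thus there
are a constant $\rho\ge1$ and closed subspaces $Y_n\subset X$ with
\begin{equation}\label{Yn}
 \codim Y_n\le\rho\sqrt{\log n},\qquad d_n(Y_n)\le\rho\qquad(n\in\mathbb N).
\end{equation}

To obtain iv), apply (P6) to $Y_n^\perp\subset X^*$. Since $X$ is reflexive, the
resulting operator is the adjoint of some $T:X\to X$. We have $\|T\|\le C$,
$\operatorname{rank}T\le C\codim Y_n$ and $(I-T)X\subset Y_n$. For
$x_1,\dots,x_n\in X$ the span of the vectors $(I-T)x_i$ is therefore
$\rho$-isomorphic to a Hilbert space. It follows that
$\|A\otimes(I-T)\|\le\rho(1+C)$ for every contraction $A$ on $\ell_2^n$.\qed

\section{Martingale blocks and the Ackermann hierarchy}

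In this section $X$ satisfies the J-L lemma, so all results of Section 1 are
available. Constants depend only on $K$ and $D$. We start with the inequality
which allows us to treat a block as a single vector. It says that $X$ has
martingale type $2$ and cotype $2$ up to an error term. What matters is that
this term depends on the number of blocks and not on their dimensions. The proof
applies Maurey's empirical method along a tree.

\begin{lemma}\label{mart}
There is a constant $B\ge1$ with the following property. Let
$\delta_1,\dots,\delta_m$ be $X$-valued martingale differences on a finite
probability space, with $\E\delta_1=0$. Put $\xi=\sum_i\delta_i$ and
$\sigma=(\sum_i\|\delta_i\|_2^2)^{1/2}$. Then
\[ \|\xi\|_2\le B\big(\sigma+m^2w(\xi)\big),\qquad
 \sigma\le B\big(\|\xi\|_2+m^2w(\xi)\big). \]
\end{lemma}

\begin{proof}
Let $r=\lceil64\rho^4m\rceil$ and let $Y=Y_{2r^m}$ be as in \eqref{Yn}. We first
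assume that all $\delta_i$ are $Y$-valued, and show that
\begin{equation}\label{inY}
 \frac\sigma{2\rho}\le\|\xi\|_2\le2\rho\sigma.
\end{equation}
Let $\mathcal A_0\subset\dots\subset\mathcal A_m$ be the filtration, with
$\mathcal A_0$ trivial. We label the $r$-ary tree of depth $m$ at random. The
root is labelled by the whole probability space. If a vertex of depth $i-1$ is
labelled by an atom $U$ of $\mathcal A_{i-1}$, its children are labelled
independently by atoms of $\mathcal A_i$, drawn with the conditional
probabilities given $U$.

For a branch $\theta\in\{1,\dots,r\}^m$, let $\delta_i'(\theta)$ be the value of
$\delta_i$ on the label of $(\theta_1,\dots,\theta_i)$. Let $b_i(\theta)$ be the
average of $\delta_i'(\theta)$ over $\theta_i$. We take $L_2$ norms with respect
to both the labelling and a uniformly distributed branch. For each fixed branch,
$(\delta_i')_i$ has the same distribution as $(\delta_i)_i$. Given the label of
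$(\theta_1,\dots,\theta_{i-1})$, the vector $b_i$ is an average of $r$
independent copies of a vector with mean zero. So (P3), applied in $Y$, gives
$\|b_i\|_2\le2\rho r^{-1/2}\|\delta_i\|_2$, and
\[ \sum_i\|b_i\|_2\le2\rho\sqrt{m/r}\;\sigma\le\frac\sigma{4\rho}. \]

Put $\xi'=\sum_i(\delta_i'-b_i)$ and
$\sigma'=(\sum_i\|\delta_i'-b_i\|_2^2)^{1/2}$. Then $\|\xi'\|_2$ and $\sigma'$
differ from $\|\xi\|_2$ and $\sigma$, respectively, by at most
$\sigma/(4\rho)$. For each fixed labelling, the $\delta_i'-b_i$ are martingale
differences in $\theta$. Their values span a subspace of $Y$ of dimension at
most $r+\dots+r^m\le2r^m$, which is $\rho$-isomorphic to a Hilbert space. We use
orthogonality there and integrate over the labellings. The result is
$\sigma'/\rho\le\|\xi'\|_2\le\rho\sigma'$, and \eqref{inY} follows.

In the general case let $b=\codim Y$. By \eqref{Yn}, $b\le Cm$. The
Kadec--Snobar theorem, applied to $Y^\perp$, and reflexivity give a projection
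$P$ on $X$ with kernel $Y$ and $\|P\|\le\sqrt b$. By \eqref{basic},
$\|P\zeta\|_2\le b\,w(\zeta)$ for every random vector $\zeta$. Since
$\delta_i\prec\xi$, we get
\[ \|P\xi\|_2\le b\,w(\xi),\qquad
 \Big(\sum_i\|P\delta_i\|_2^2\Big)^{1/2}\le\sqrt m\,b\,w(\xi). \]
It remains to apply \eqref{inY} to the differences $(I-P)\delta_i$.
\end{proof}

Fix an integer $N_1\ge\max\{N_0,10\}$ so large that
\[ \eps:=\sum_{t\ge N_1}\Big(\frac t{\Psi(t)}+\frac1{\sqrt{\Psi(t)}}\Big)
 \le\frac1{4B}. \]
The next proposition joins estimates on $m$ consecutive, overlapping ranges of
dimensions. The loss does not depend on $m$.

\begin{prop}\label{glue}
There is a constant $C_5\ge1$ with the following property. Let $\Lambda\ge1$ and
let $n_0,\dots,n_m$ be integers such that $n_0\ge\max\{N_1,m^2\}$ and
\[ n_i\ge\Psi^{(4)}(n_{i-1}),\qquad
 \Delta\big(n_{i-1},\Psi^{(4)}(n_i)\big)\le\Lambda\qquad(1\le i\le m). \]
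Then $\Delta(n_0,n_m)\le C_5\Lambda$.
\end{prop}

\begin{proof}
Let $\rk\eta\le n_m$ and $\|\eta\|_2=1$. Put $\omega=w(\eta)$ and $M=\pi(\eta)$,
and choose $\xi\prec\eta$ with $\|\xi\|_2=M$. By (P1) we may assume that $\xi$
and $\eta$ have mean zero and that $\|\xi\|=M$ and $\|\eta\|=1$ pointwise. Write
$\xi=A\eta$ with a contraction $A$. Apply Lemma \ref{filtration} separately to
$\xi$ and to $\eta$. Put
\[ r_i=\Psi(n_i),\qquad s_i=\Psi(r_i),\qquad t_i=\Psi(s_i), \]
so that $r_1<s_1<t_1<r_2<\dots<t_m$. We define the blocks
\[ \delta_1=\xi[s_1],\quad\zeta_1=\eta[t_1],\qquad
 \delta_i=\xi[s_i]-\xi[s_{i-1}],\quad\zeta_i=\eta[t_i]-\eta[r_{i-1}]
 \quad(2\le i\le m). \]

\emph{Splitting $\xi$.} The vector $\xi-\xi[s_m]$ has rank at most $n_m$. By
\eqref{basic} its $L_2$ norm is at most $M\sqrt{n_m}/s_m\le M/2$. Since
$\xi[s_m]\prec\eta$, Lemma \ref{mart} gives
\begin{equation}\label{g1}
 M\le2\|\xi[s_m]\|_2\le2B\Big(\Big(\sum_i\|\delta_i\|_2^2\Big)^{1/2}+m^2\omega\Big).
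\end{equation}

\emph{Comparing the blocks.} We have $\delta_i=P_i\xi$ for an orthogonal
projection $P_i$ of rank at most $\Psi(s_i)=t_i$. Put $Q_1=0$. For $i\ge2$ let
$V_i$ be the space of scalar functions which are measurable at level $r_{i-1}$
of the filtration of $\eta$, and let $Q_i$ be the orthogonal projection onto
$P_iA(V_i)$. Its rank is at most $\Psi(r_{i-1})=s_{i-1}$, and
$(I-Q_i)P_iA\,\eta[r_{i-1}]=0$. Therefore, for all $i$,
\[ \delta_i=(I-Q_i)P_iA\,\zeta_i+(I-Q_i)P_iA\,(\eta-\eta[t_i])+Q_i\delta_i. \]
The first term is $\prec\zeta_i$. The second has rank at most $t_i$ and $w$-norm
at most $1/t_i$. For $i\ge2$ the third has rank at most $s_{i-1}$, and its
$w$-norm is at most $M/s_{i-1}$ because $\delta_i\prec\xi-\xi[s_{i-1}]$. By
\eqref{basic},
\[ \|\delta_i\|_2\le\pi(\zeta_i)+t_i^{-1/2}+Ms_{i-1}^{-1/2}, \]
where the last term is absent for $i=1$.

Next, $\rk\zeta_i\le\Psi(t_i)=\Psi^{(4)}(n_i)$, so the hypothesis gives
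\[ \pi(\zeta_i)\le\Lambda\big(\|\zeta_i\|_2+n_{i-1}w(\zeta_i)\big). \]
Here $w(\zeta_1)\le\omega$. For $i\ge2$ we have
$\zeta_i\prec\eta-\eta[r_{i-1}]$, and thus $w(\zeta_i)\le1/\Psi(n_{i-1})$. By
the definition of $\eps$ we conclude that
\begin{equation}\label{g2}
 \Big(\sum_i\|\delta_i\|_2^2\Big)^{1/2}
 \le\Lambda\Big(\Big(\sum_i\|\zeta_i\|_2^2\Big)^{1/2}+n_0\omega+\eps\Big)
 +\eps+\eps M.
\end{equation}

\emph{Reassembling $\eta$.} The martingale
$0,\eta[r_1],\eta[t_1],\dots,\eta[r_m],\eta[t_m]$ has $2m$ differences. Each
$\zeta_i$ is a sum of at most three of them, and each difference occurs in at
most two of the $\zeta_i$. Lemma \ref{mart} therefore gives
\begin{equation}\label{g3}
 \Big(\sum_i\|\zeta_i\|_2^2\Big)^{1/2}\le\sqrt6\,B\,(1+4m^2\omega).
\end{equation}
Insert \eqref{g2} and \eqref{g3} into \eqref{g1}. Since $2B\eps\le\frac12$,
$m^2\le n_0$ and $\Lambda\ge1$, we obtain $M\le C_5\Lambda(1+n_0\omega)$ with
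$C_5$ depending only on $B$.
\end{proof}

Now we iterate. For integers $a\ge N_1$ define
\[ f_0(a)=\Psi^{(4)}(a),\qquad f_{j+1}(a)=f_j^{(\lfloor\sqrt a\rfloor-1)}(a). \]
By induction, each $f_j$ is non-decreasing and $f_j\ge\Psi^{(4)}$.

\begin{prop}\label{hier}
There is a constant $C_6\ge1$ such that
\[ \Delta\big(a,\Psi^{(4)}(f_j(a))\big)\le C_6C_5^{\,j}
 \qquad\text{for all $j\ge0$ and all integers $a\ge N_1$.} \]
In particular, $d_n(X)\le C^{1+\alpha(n)}$ for all $n$.
\end{prop}

\begin{proof}
For $t\ge10$ we have $\Psi(t)\le\exp\exp t$. Hence
$\log^{(16)}\Psi^{(8)}(a)\le a$, and the case $j=0$ follows from Proposition
\ref{logs} with $C_6=\max\{1,c_{16}\}$.

Assume the estimate for $j$ and let $a\ge N_1$. Put $m=\lfloor\sqrt a\rfloor$
and $n_i=f_j^{(i)}(a)$ for $0\le i\le m$. The hypotheses of Proposition
\ref{glue} hold with $\Lambda=C_6C_5^j$, so $\Delta(a,n_m)\le C_6C_5^{j+1}$.
Since
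\[ \Psi^{(4)}(f_{j+1}(a))=\Psi^{(4)}(n_{m-1})\le n_m, \]
the estimate holds for $j+1$.

It remains to compare $f_j$ with the Ackermann hierarchy. We claim that
\begin{equation}\label{ack}
 f_j\big((h+1)^2\big)\ge\big(F_j(h)+1\big)^2\qquad(h\ge N_1).
\end{equation}
This is clear for $j=0$. If it holds for $j$, then $h$ applications give
\[ f_{j+1}\big((h+1)^2\big)=f_j^{(h)}\big((h+1)^2\big)
 \ge\big(F_j^{(h)}(h)+1\big)^2=\big(F_{j+1}(h)+1\big)^2. \]
Now take $a=(N_1+1)^2$ and $j=\alpha(n)$. Then
$f_j(a)\ge F_j(N_1)\ge F_j(2)\ge n$. By (P2) and \eqref{basic},
\[ d_n(X)\le(1+a)\,\Delta(a,n)\le(1+a)\,C_6\,C_5^{\alpha(n)}.\qedhere \]
\end{proof}

This completes the proof of Theorem \ref{main}.

\begin{frem}\mbox{}
\begin{enumerate}
\item Condition iii) passes to subspaces, and condition iv) passes to $X^*$ by
taking adjoints. Since $X$ is reflexive, every closed subspace and every
quotient of $X$ or $X^*$ satisfies the J-L lemma if $X$ does.

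\item In iii) and iv), $\log n$ may be replaced by $\log^*n$, or by the inverse
of any fixed $F_j$ with $j\ge2$. To see this, let $a\ge N_1$ be minimal with
$f_{j+1}(a)\ge n^4$. For large $n$, Propositions \ref{hier} and \ref{asymp} give
a subspace $Y$ of codimension $O(a^2)$ with $d_{n^2}(Y)\le3C_6C_5^{j+1}$. For
large $h$ we have $F_{j+1}(h)\ge F_j^{(3)}(h)\ge F_j(h^4)^4$, so \eqref{ack}
gives $a^2=O(F_j^{-1}(n))$. The deduction of iv) and iii) from the existence of
$Y$ is unchanged.

\item A weak Hilbert space with a symmetric basis is isomorphic to a Hilbert
space \cite{P3}. So, up to isomorphism, $\ell_2$ is the only Orlicz sequence
space which satisfies the J-L lemma.

As a by-product we also see that no unbounded growth condition on $d_n(X)$
implies the J-L lemma, a possibility raised in \cite[Section 4, item 3]{JN}.
Given $1\le f(n)\uparrow\infty$, choose $k_j$ with $f(k_j)\ge j$ for $j\ge2$.
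Define $p_j>2$ by $n_j^{1/2-1/p_j}=j$, where $n_j$ is so large that $p_j\le4$
and $k_j^{1/2-1/p_j}\le2$. Let $X=(\sum_j\ell_{p_j}^{n_j})_2$. By Lewis' theorem
\cite{LE}, $d_n(L_p)\le n^{|1/2-1/p|}$, and so
\[ d_n(X)\le\sup_j\min\{j,n^{1/2-1/p_j}\}\le\max\{2,f(n)\}. \]
A uniformly distributed vector of signs $\eta$ in $\ell_{p_j}^{n_j}$ has
$w(\eta)=1$, $\|\eta\|_2=n_j^{1/p_j}\ge(\log n_j)^{1/4}$ and
$\pi(\eta)=\sqrt{n_j}=j\|\eta\|_2$. Thus ii) fails.

\item The linearity of $L$ was essential in Lemma \ref{reduce} and Proposition
\ref{start}. Our results say nothing about dimension reduction by nonlinear
maps.
\end{enumerate}
\end{frem}

\noindent 2020 Mathematics Subject Classification: Primary 46B07; Secondary
46B85, 46B09, 47B10.

\end{document}
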